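# Orthogonal Range Searching in Polylogarithmic Time without Extra Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Range trees answer box queries in polylogarithmic time, but from dimension three on, even their compressed versions take superlinear space. We show that no extra space is needed. In any fixed dimension, n points can be kept in an array of exactly n cells, with nothing else stored, so that range counting, range selection, insertion and deletion take polylogarithmic time. A dynamic relation of any fixed arity supports the same operations in essentially its entropy. This answers questions of Barbay, Claude and Navarro. All algorithms are deterministic and all bounds are worst-case. The main tool is a deterministic function-inversion index that is built in near-linear time and sublinear space.

## 1. Introduction

Barbay, Claude and Navarro [BCN] define 27 operations on a binary relation between labels and objects. They leave three questions open, among others:

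- Can one efficiently count and select the *distinct* labels or objects in a rectangle?
- How much functionality is possible in space close to the entropy of the relation?
- What can be done for d-ary relations?

The first question already contains three-dimensional range counting. Take points (aᵢ, bᵢ, i), 0 ≤ i < n, in rank space, and relate label i to the objects n−1−aᵢ and n+bᵢ. In the rectangle [0,c] × [n−1−a, n+b], the number of pairs minus the number of distinct labels is

#{i ≤ c : aᵢ ≤ a and bᵢ ≤ b}.

So the underlying problem is an old one: *how much space does polylogarithmic-time range searching need?*

### Previous bounds

Throughout, the dimension d is fixed.

- **Polylogarithmic time.** Chazelle [C88] achieved O(n) words for d = 2. For counting with d ≥ 3, the best bound is O(n(log n/log log n)^(d−2)) words, with query time O((log n/log log n)^(d−1)) [JMS]. Reporting structures for general boxes are also superlinear; see [CLP].
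- **Linear space.** For general boxes and d ≥ 3, the best query time is O(n^ε) [BM].
- **No extra space.** The implicit kd-tree has query time O(n^(1−1/d)) [M79, BCC]. Logarithmic time is known for searching a static table under any *single* coordinate [FMN+].
- **Succinct space.** Farzan, Gagie and Navarro [FGN] store a static two-dimensional grid of entropy H in H+o(H) bits, with polylogarithmic counting, reporting and selection of points. For d ≥ 3, the succinct structure of [IS] has query time about n^(1−2/d).

### Results

**Theorem 1 (linear space).** Let d ≥ 2. A set of n points in d dimensions can be stored in O(n) words so that the points in a box are counted in time

O(log^(4d−3) n · (log log n)³).

Reporting them takes an additional O(log^(2d−1) n · (log log n)³) time per point. The construction is deterministic and uses n log^O(1) n time and O(n) words.

The next two theorems are the main results. The first uses the strict implicit model:

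- The n current points, which are distinct, occupy an array of n cells.
- An algorithm may compare coordinates, swap cells, and use O(1) registers of O(log n) bits. Queries may also swap cells.
- Only the array and the number n survive between operations.
- An insertion appends a cell. A deletion moves the deleted point to the last cell and discards that cell.

**Theorem 2 (no extra space).** In this model, each of the following takes deterministic worst-case time log^O(1) n:

- inserting or deleting a point;
- counting the points in a box;
- finding the k-th point of a box in the order of any given coordinate.

In particular, reporting takes polylogarithmic time per point.

**Theorem 3 (entropy space).** Fix c > 0. Let R be a d-ary relation in a product of integer ranges with U possible tuples. Put L = ⌈log U⌉ and H = log C(U,|R|), where C denotes the binomial coefficient. Then R can be maintained in

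H + O(H/L^c) + L^O(1) bits,

including working space, where H refers to the current relation. Each of the following takes deterministic worst-case time L^O(1):

- inserting or deleting a tuple;
- counting the tuples in a box;
- selecting the k-th tuple of a box under any lexicographic order of the attributes;
- for d = 2, each of the 27 operations of [BCN], with listing operations charged per output item.

The exponents are large, and I do not claim that they are optimal. Chazelle's pointer-machine space lower bound [C90] assumes constant time per reported point, so it does not conflict with these theorems.

### Method and credit

A range tree stores the same points in polylogarithmically many sorted orders. Given a sparse sample of one order, it is easy to find the bucket of that order containing a given point. We store only the samples, and recover a bucket by *inverting* the map from points to buckets.

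Inversion by chains is due to Hellman [H] and Fiat and Naor [FN]. The layered "rainbow" form is due to Oechslin [O] and is analysed rigorously in [DGYZ, NS].

Aronov, Cardinal, Dallant and Iacono [ACDI] introduced the combination of inversion with dyadic boxes. They search implicitly defined point sets, with polynomial query times. Range reporting is also among the applications of [DGYZ], a paper I know only in part. Inversion has been used to save space in nearest-neighbour search [Mc] and text indexing [BBM]. Kuszmaul and Kuszmaul [KK] give randomized dynamic inversion.

A randomized static structure with linear space and some polylogarithmic query time can be obtained by rerunning the argument of [ACDI] with polylogarithmic parameters. I have not seen this consequence stated.

Theorems 2 and 3 need more. The schemes above have randomized preprocessing, whereas we must rebuild the index deterministically inside o(n) bits. In the implicit model, we must also do so while deleted points disappear and can no longer be compared. Lemma 4 and Section 5 solve these two problems.

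We also use XOR displacements chosen by conditional expectations [HMP], global rebuilding [Ov], and the encoding of bits by the order of pairs [M86].

### Conventions

Write [n] = {0,…,n−1}. Logarithms are binary. Outside the implicit model we use a word RAM with Θ(log n)-bit words, or Θ(L)-bit words in Theorem 3. Space is the length of the prefix of memory in use.

"Search tree" means a worst-case balanced tree with subtree counts. The only other data structure we import is the following.

**Dynamic range tree [WL].** For fixed d, a set of s points can be maintained under insertions, deletions and box-counting queries in log^O(1) s worst-case time per operation, using only comparisons on coordinates.

## 2. Deterministic inversion in small space

**Lemma 4.** Let N, B, t ≥ 2 be powers of two with B²t³ ≤ N. Let f : [N] → [N] be given by an oracle, with |f⁻¹(y)| ≤ B for every y.

There is an index of O((N/t) log t) words that lists f⁻¹(y) in O(Bt² log t) steps. Each step takes one oracle call and O(log N) time. The index is built deterministically in the same space, using N(Bt log N)^O(1) time and oracle calls.

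**Proof.** Call the elements of the domain *items*. Identify [N] with F₂^ℓ, where ℓ = log N.

**Step 1: a linear colouring.** We construct a linear map χ : F₂^ℓ → F₂^r, where 2^r = Bt. Call an item x *bad* if some x′ ≠ x has both f(x′) = f(x) and χ(x′) = χ(x). We ensure that at most N/t items are bad.

There are at most NB ordered pairs x ≠ x′ with f(x) = f(x′). They can be enumerated in O(N/t) words. Split [N] into t windows of N/t items. For each window, sort its items by f-value, scan all x′, and look up f(x′).

Choose the rows of χ one at a time. Each new row a will separate at least half of the pairs not yet separated. To choose it, fix a₀, a₁, … in order. If the highest set bit of x⊕x′ is bit i, then a·(x⊕x′) equals aᵢ plus a quantity that is already fixed. One enumeration finds the value of aᵢ that separates at least half of these pairs.

After r rows, at most NB/2^r = N/t ordered pairs remain unseparated. So at most N/t items are bad, and we store them. We also store the columns of χ, so that χ can be evaluated in O(log N) time.

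**Step 2: chains.** For each layer i = 0, 1, … and each colour a ∈ F₂^r, we will choose a shift s(i,a) ∈ [N]. Its default value is 0. Define

gᵢ(z) = z ⊕ s(i, χ(z)).

Consider the graph with edges (i,z) → (i+1, f(gᵢ(z))). Such an edge *covers* the item gᵢ(z). We build vertex-disjoint paths in this graph, called *chains*. An item is *covered* if some chain edge covers it.

At each layer exactly m = N/(Bt) chains are present. Their current values z are distinct and are called *heads*. We start with the heads 0,…,m−1.

A *working layer* i is processed as follows. Let T be the set of values taken so far in layer i+1, initially empty. Process the colours one at a time. For colour a, let Z be the set of heads of colour a in layer i, and put

F = {bad items} ∪ f⁻¹(T).

Then |F| ≤ N/t + Bm = 2N/t. Choose s = s(i,a) as described in Step 3. Keeping F fixed, do the following for each z ∈ Z:

- If z⊕s ∈ F, end the chain at (i,z).
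- Otherwise extend it to (i+1, f(z⊕s)) and add f(z⊕s) to T.

The new values are distinct. They avoid the values taken by earlier colours, by the definition of F. For distinct z, z′ ∈ Z, the items z⊕s and z′⊕s have the same colour because χ is linear. If they had the same f-value, both would be bad, and neither chain would have been extended.

After the last colour, start m−|T| new chains in layer i+1, at the smallest values outside T.

After every t working layers, insert a *cut layer*, at which all chains end. Then m new chains start in the next layer. So every chain has at most t edges.

Stop, and end all chains, when fewer than 8N/t items are uncovered at the start of a layer.

**Step 3: choosing a shift.** Let u ≥ 8N/t be the number of uncovered items at the start of the layer. Let W be the set of items still uncovered when colour a is reached. A layer covers at most m items, so

|W∖F| ≥ u − m − 2N/t ≥ u/2.

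Define a weight ω(x) to be 1 on W∖F, to be −ut/(8N) on F, and to be 0 elsewhere. For uniformly random s, each z⊕s is uniform on [N]. Therefore

E[ Σ_{z∈Z} ω(z⊕s) ] ≥ |Z| · ( u/(2N) − (ut/(8N))(2/t) ) = |Z|u/(4N).  (1)

We find an s that attains at least this expectation by fixing its bits from the top. For a k-bit prefix σ, the sum of the objective over all completions of σ equals

Σ_{x∈[N]} ω(x) · #{z ∈ Z : the top k bits of z⊕x are σ}.  (2)

Each count takes two binary searches in the sorted set Z. We evaluate (2) for both extensions of the current prefix and keep the better one. Scaling by 8N makes all the numbers integers of O(log N) bits.

It remains to generate the values ω(x) in small space. Membership in F is tested using the stored bad items, the set T, and one call to f. The set W is too large to store, so we process [N] in t windows. For each window, we replay all chains built so far and mark the items of the window that they cover. A chain can be replayed from its first vertex and its length.

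**Step 4: counting layers and chains.** Number the working layers consecutively. Suppose the j-th one starts with uⱼ uncovered items, newly covers hⱼ = uⱼ − uⱼ₊₁ items, and ends eⱼ chains. Summing the bound (1) over the colours gives

hⱼ − (uⱼt/(8N)) eⱼ ≥ m uⱼ/(4N) = uⱼ/(4Bt).  (3)

First, (3) gives uⱼ₊₁ ≤ (1 − 1/(4Bt))uⱼ. So there are at most 4Bt ln t + 1 working layers.

Second, (3) gives

eⱼ ≤ (8N/t) · hⱼ/uⱼ ≤ (8N/t) · ln(uⱼ/uⱼ₊₁).

Every uⱼ₊₁ is at least 8N/t − m ≥ N/t. The sum therefore telescopes to Σeⱼ ≤ (8N/t) ln t.

The O(B log t) cut layers and the final layer end m chains each. In total there are O((N/t) log t) chains.

**Step 5: the index and the query.** We store:

- the map χ;
- the O(B²t² log t) shifts, which fit in the space bound because B²t³ ≤ N;
- the first and last vertex of every chain, sorted by last vertex;
- the fewer than 8N/t uncovered items, sorted by f-value.

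To list f⁻¹(y), first look up y among the uncovered items. Then, for every layer i, walk from (i,y) for at most t edges, without passing the final layer. Stop at the first vertex that is the end of a chain. If there is one, replay that chain and output the items it covers that have f-value y. Discard duplicates.

Suppose x ∈ f⁻¹(y) is covered by a chain edge entering layer i. Then (i,y) lies on that chain, and the walk from (i,y) follows it. Chains are vertex-disjoint, so the first chain end that the walk meets is the end of this chain. Hence x is output.

There are O(Bt log t) layers, each costing O(t) steps. This gives the query bound.

The construction performs (Bt log N)^O(1) scans of [N] and replays of the chains, whose total length is O(N log t). It holds only the index, one window, the bad items and the current heads. ∎

## 3. A small static index

**Lemma 5.** Let an oracle give M distinct keys κ(0),…,κ(M−1), each of O(1) words, and let τ ≥ 2. There is an index of O(M/τ + τ⁵) words that counts the keys in an interval in O(τ³ log³τ) steps. It reports their positions in O(τ² log³τ) further steps each. A step takes one oracle call and O(log(Mτ)) time.

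The index is built deterministically in the same space, using M(τ log M)^O(1) time and oracle calls.

**Proof.** Choose powers of two B = Θ(τ) and t = Θ(τ log τ). Cut the sorted order into buckets of B keys, the last possibly smaller, and store the first key of each bucket. These keys are found in at most B scans. Each scan extracts the next ⌈M/B⌉ smallest keys with a heap.

Let N be the least power of two that is at least max(M, B²t³). For x < M, let f(x) be the number of the bucket containing κ(x). This takes one oracle call and one binary search. For x ≥ M, put f(x) = x. Every preimage has size at most B, so Lemma 4 applies. Its space is O(N/τ) = O(M/τ + τ⁵).

A query interval consists of a run of whole buckets and parts of at most two others. To count, list the two partial buckets and add the known sizes of the whole ones. To report, list the whole buckets too. Each listing costs O(Bt² log t) = O(τ³ log³τ) steps. ∎

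**Proposition 6.** Let an oracle give an array p(0),…,p(n−1). Each entry is a point of [V]^d or a blank. Let log(nV) = O(L), and fix c. There is an index of O(n/L^c) + L^O(1) words that counts the points in a box using L^O(1) time and oracle calls. It is built deterministically in the same space, using (n+1)L^O(1) time and oracle calls.

**Proof.** Put λ = ⌈log V⌉+1 and K = λ^(d−1). For each x ∈ [n] and each level vector h ∈ [λ]^(d−1), define the key

( h, ⌊p₁(x)/2^(h₁)⌋, …, ⌊p_{d−1}(x)/2^(h_{d−1})⌋, p_d(x), x ).

Order the keys lexicographically. A blank entry gets the key (∞,h,x). This gives M = nK distinct keys, each computable from one oracle call in constant time.

Split each of the first d−1 sides of a query box into at most 2λ dyadic intervals. This partitions the box into O(K) boxes. The points of each one correspond bijectively to the keys in a single interval.

Now apply Lemma 5 with τ = ⌈2KL^c⌉. ∎

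**Proof of Theorem 1.** Store the points, their coordinate ranks and the d sorted coordinate lists. Binary search translates a query to rank space, so V = n.

Use the preceding construction with τ = K = Θ(log^(d−1) n). The space is O(n + K⁵) = O(n). Counting takes O(K · K³ log³K · log n) time. Reporting adds O(K² log³K · log n) time per point. ∎

## 4. Snapshots

We use the following form of global rebuilding three times.

Consider an object whose size m changes by at most one per update. The parameter L is either fixed with log m = O(L), or is Θ(log m). A *snapshot* is the state of the object at some moment. Suppose we have three things.

1. A static index for a snapshot. It is built from an oracle in (m+1)L^O(1) time and calls, within O(m/L^c) + L^O(1) words.
2. A *journal* for the snapshot. It is initially empty and takes L^O(1) time and words per later update. Maintaining it may involve queries to the object as it stands just before a change.
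3. Two procedures, each taking L^O(1) time. One simulates the snapshot's oracle from the current object and the journal. The other answers a current query using the index and the journal.

**Lemma 7.** Under these assumptions, queries and updates take worst-case time L^O(1), using O(m/L^c) + L^O(1) additional words.

**Proof.** Divide time into epochs. An epoch that starts at size m lasts max(1, ⌈m/L^e⌉) updates. Choose the constant e large enough that a journal spanning two epochs fits in the space bound.

Take a snapshot at the start of each epoch, which only means opening a new journal. Build its index during the epoch, doing L^O(1) work after each update. The simulated oracle is unaffected by these updates. Meanwhile, answer queries from the previous snapshot, and discard that snapshot when the epoch ends.

Only two snapshots exist at once. During the life of either, m+1 changes by at most a constant factor. Each snapshot gets a constant number of memory regions, which are reused two epochs later. The regions are interleaved in memory. ∎

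## 5. Proof of Theorem 2

We first give a structure that uses O(n/log⁴n) auxiliary words and stores no coordinates. Then we encode those words in the order of the array.

Assume that n exceeds a suitable constant. Smaller sets are scanned directly, and the structure is built from scratch, in constant time, whenever n rises to the threshold.

For now, points sit in numbered *slots*. An update consists of O(1) elementary changes of two kinds:

- *vacating* a slot, whose point can still be read during the change;
- *filling* a vacant slot.

Between updates, the filled slots are exactly [n]. Snapshots are taken, and background work is done, only at those times.

Let ≺ⱼ order the points by coordinate j, with ties broken lexicographically.

### 5.1 Rank and select in each coordinate

Fix j. Partition the order ≺ⱼ into consecutive *slabs* of Θ(log⁴n) points. The smallest point of a slab is its *leader*. A search tree stores the leaders' slot numbers and the slab sizes. We keep its nodes contiguous by moving the last node into any hole.

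Let f(x) be the slot of the leader of the slab containing the point in slot x. One tree search evaluates f. For a vacant slot x, put f(x) = x.

If we can list f⁻¹(y), then we can list and sort any slab. Together with the tree, this gives the rank of any point or query coordinate. It also gives the slot of the point of any given rank.

**Listing preimages.** Apply Lemma 7. The static index is that of Lemma 4, with the domain padded by vacant slots to a power of two, B = Θ(log⁴n) and t = Θ(log⁵n). It takes O(n/log⁴n) words.

The journal records every slot that has been vacated, filled, or given a new f-value. It keeps the slot's snapshot value and its current value. It is searchable both by slot and by current value.

The snapshot value of f(x) is read from the journal if x is recorded there. Otherwise it equals the current value. The current preimage of y consists of the unrecorded members of its snapshot preimage, together with the recorded slots whose current value is y.

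**Maintaining slabs.** Keep a parameter b, and reset it to ⌈log⁴n⌉ whenever log⁴n leaves [b/2, 2b]. Call a slab *proper* if its size is in [b, 2b). To *repair* a slab, merge it with O(1) neighbours until it has at least b points, and cut the result into proper slabs.

Each elementary change repairs the slab it touches. Each update also repairs one improper slab, if there is one. It is found by keeping the minimum and maximum slab size in each subtree.

After a reset there are O(n/log⁴n) improper slabs, and the next reset is at least n/2 updates away. So all are repaired in time, and slab sizes remain Θ(log⁴n).

For each change or repair, first list the O(1) slabs involved. Then alter the tree and record their O(log⁴n) slots in the journals.

Thus rank and select in all d orders take worst-case polylogarithmic time, using O(n/log⁴n) words.

### 5.2 Boxes

Apply Lemma 7 again, on top of Section 5.1. For a snapshot, let p(x) be the vector of the d ranks that the point in slot x had *at the time of the snapshot*. The static index is Proposition 6 applied to p.

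Call a snapshot point a *survivor* if its slot has not been vacated since the snapshot, and a *ghost* otherwise. Call a point *new* if it was placed in its slot after the snapshot. The journal has two parts.

**Ghosts.** Just before vacating a survivor's slot x, compute p(x) as described below, and store it under x. Insert p(x) into a dynamic range tree. For each j, insert pⱼ(x) into a search tree Gⱼ.

**New points.** Give each new point a handle. For each j, keep all handles in a list represented by a balanced tree. Handles of new points that are later removed stay in the lists, marked dead. Live handles appear in the order ≺ⱼ. A new handle is placed just after its live predecessor, or at the front if it has none. That predecessor is found by binary search among the live handles.

The relative order of two handles never changes, and it can be determined without reading any point. We keep the live handles in a dynamic range tree that compares them by their list positions. This range tree therefore never needs a deleted point.

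**Simulating p.** Let θⱼ(ρ) be the ρ-th nonnegative integer not in Gⱼ, counting from zero. It is computable by binary search.

For a ghost, p(x) is stored. For a survivor, take its current rank in ≺ⱼ and subtract the number of live new points before it. The result ρ is its rank among the survivors. The survivors occupy, in order, exactly the snapshot ranks outside Gⱼ. Hence pⱼ(x) = θⱼ(ρ).

**Counting.** By Section 5.1, each side of a query box is the difference of two prefixes of a current order ≺ⱼ.

Consider a prefix with r points. A binary search finds the number r′ of them that are new. The survivors in the prefix are exactly those with pⱼ < θⱼ(r−r′). The new points in it are the first r′ live handles of list j.

The query therefore becomes a box Q in snapshot rank space and a box Q′ over the handles. The answer is

(snapshot points in Q) − (ghosts in Q) + (live handles in Q′).

**Selection.** The counting procedure accepts any intervals of current ranks. To find the k-th point of a box in the order ≺ⱼ, binary search on the upper end of the j-th interval. Then select that rank using Section 5.1.

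There is no circularity, since Section 5.1 never calls this layer.

### 5.3 Removing the auxiliary memory

Group the array into pairs of cells (2q, 2q+1). Slot 2q denotes the lexicographically smaller point of the pair, and slot 2q+1 the larger. An unpaired last cell is its own slot.

The physical order of a pair encodes one bit. The bit is read by comparing the two points and is changed by swapping them. Swapping does not change the contents of any slot.

We use a memory layout that does not depend on n. Write each auxiliary word as a self-delimiting string of O(log n) bits. Store bit k of word i in pair q, where the binary expansion of q, read from the low end, is the Elias gamma code of k+1 followed by the bits of i.

The gamma code is prefix-free and has length 2⌊log(k+1)⌋+1. So this assignment is injective, and q < 2(i+1)(k+1)².

The O(n/log⁴n) words in use therefore lie within the first O(n/log²n) pairs. A word is accessed in polylogarithmic time with O(1) registers. No word is read before it is written, so the memory needs no initialization. All scratch space and the state of the background computations are kept in this memory.

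Finally, an insertion or deletion affects at most two pairs: the pair holding the deleted point, and the last, possibly incomplete, pair. Vacate their slots, move the points, restore any encoded bit that is in use, and fill the resulting slots. These are O(1) elementary changes, as assumed. ∎

## 6. Proof of Theorem 3

Put μ = min(|R|, U−|R|). Then H ≥ μ, because C(U,μ) ≥ C(2μ,μ) ≥ 2^μ. Put λ = ⌈L^c⌉ and b = λ²L.

### 6.1 Storing the relation

View R as a string of U bits, in the lexicographic order of tuples. A *transition* is a position whose bit differs from the preceding bit. There are at most 2μ transitions.

Partition the string into blocks that each contain at least b and fewer than 2b transitions. If there is only one block, it may contain fewer. There are O(μ/b+1) blocks.

Consider a block of length s with k ones, and let ν = min(k, s−k). Encode it in one of two ways.

- If ν ≥ 2bL, list its transitions. This takes at most 2bL ≤ ν ≤ log C(s,k) bits.
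- Otherwise, let x₁ < … < x_ν be the positions of its minority bit within the block, and store the integer Σᵢ C(xᵢ,i). This standard subset code takes ⌈log C(s,k)⌉ bits.

Both codes can be converted to and from the list of transitions in L^O(1) time. A search tree stores an O(1)-word header for each block: its length, its numbers of ones and transitions, its first bit, and a pointer to its code.

The product of the numbers C(s,k) over all blocks is at most C(U,|R|). So the codes take H + O(μ/b+1) bits in total.

We can count the ones in any prefix by searching the tree and decoding one block. Binary search then finds the i-th one or the i-th zero. Flipping a bit changes at most two transitions, so it is handled by decoding, recutting and re-encoding O(1) adjacent blocks.

Store each code in a doubly linked list of pages of λ words. Keep the pages contiguous by moving the last page into any hole, and do the same for the tree nodes. Links cost a fraction O(1/λ) of the space, and each block wastes at most one page. The pages therefore take

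H + O(H/λ) + O((μ/b+1)λL) = H + O(H/λ) + L^O(1) bits.

The tree takes O(μ/λ² + L) bits.

### 6.2 Counting and selecting tuples

Apply Lemma 7 with size μ. For a snapshot R₀, the journal keeps R∖R₀ and R₀∖R, both in lexicographic search trees and in dynamic range trees.

Correcting the current prefix counts by the journal gives prefix counts in R₀. Binary search then gives the i-th tuple of R₀ or of its complement.

Let M₀ be the smaller of R₀ and its complement. Index its sorted list of tuples by Proposition 6, using O(μ/λ²) + L^O(1) bits. This gives |R₀∩Q| for any box Q, subtracting from the volume of Q if M₀ is the complement. The two range trees correct this number to |R∩Q|.

The k-th tuple of a box under any lexicographic order is found by one binary search per attribute.

### 6.3 Distinct labels and objects

Let d = 2. We count the labels in [α,β] that are related to some object in [x,y]. For each snapshot we define a three-dimensional point set X(R). The definition depends on which set M₀ is, and it stays fixed for the life of that snapshot.

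**Case M₀ = R₀.** For each (γ,z) ∈ R, include the point (γ,z,z′). Here z′ is one more than the preceding object related to γ, or 0 if there is none. A label is counted exactly once, at its first object in [x,y]. So the answer is the number of points with

α ≤ γ ≤ β, x ≤ z ≤ y, z′ ≤ x.

**Case M₀ is the complement of R₀.** For each label γ and each maximal interval [z′,z] of objects unrelated to γ, include the point (γ,z,z′). A label has no object in [x,y] exactly when one such interval contains [x,y], and that interval is unique. So the answer is β−α+1 minus the number of points with

α ≤ γ ≤ β, z ≥ y, z′ ≤ x.

In both cases, each element (γ,z) of M₀ gives one point of X(R₀) or a blank. This entry is computed by binary search using box counts in R₀. So after building the index of Section 6.2, we can build a second index, for X(R₀), by Proposition 6.

One update of R changes O(1) points of X(R). These points are found using box counts in R just before the update. The journal keeps the added and removed points in dynamic range trees, which correct the static counts.

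Distinct objects are counted symmetrically.

We now have the operations `rel_num`, `lab_num` and `obj_num` of [BCN]. Each of their rank operations is a sum of at most two such counts. Each select or minimum operation is obtained by O(1) binary searches on such counts. Each access operation is repeated selection. This covers all 27 operations.

### 6.4 Total space

Everything other than the pages, including working space, takes O(μ/λ²) + L^O(1) bits. Interleave this auxiliary memory with the pages, placing one auxiliary word after every λ page words.

Up to an additive L^O(1), the prefix of memory in use has length at most

max{ (1+1/λ) · (page space), (λ+1) · (auxiliary space) }.

Since μ ≤ H, this is at most H + O(H/L^c) + L^O(1) bits. ∎
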